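\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\D{\mathbb{D}}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\cH{\mathcal{H}}
\def\cE{\mathcal{E}}
\def\eps{\varepsilon}
\def\ol{\overline}
\def\tom{\widetilde{\omega}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{remark}[mydef]{Remark}
\theoremstyle{plain}
\newtheorem{myth}[mydef]{Theorem}
\newtheorem{mypr}[mydef]{Proposition}
\newtheorem{mylem}[mydef]{Lemma}
\newtheorem{mycor}[mydef]{Corollary}

\begin{document}

\title[Lyapunov exponents in large genus and Kleinian groups]
{Lyapunov exponents and Oseledets spaces of strata in large genus and Kleinian groups}
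\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Translation surfaces, Hodge bundle, Lyapunov exponents, large genus, quasi-Fuchsian groups}
\subjclass[2010]{30F30, 30F40, 30F60, 37D25}

\begin{abstract}
The large genus asymptotics of Masur--Veech volumes and Siegel--Veech constants, conjectured by A. Eskin and A. Zorich, are now theorems. They determine the sum of the Lyapunov exponents of the Hodge bundle.

Here we study the individual exponents and the stable Oseledets space, for all non-hyperelliptic components of all strata. We show that all but $\eps g$ of the positive exponents exceed a constant $\delta(\eps)>0$ which depends neither on the genus nor on the stratum. For differentials with a single zero, it follows that exactly the last $o(g)$ exponents tend to zero. We also show that the quadratic differential attached to the stable space is asymptotically the Schwarzian derivative of a Kleinian group on the Bers boundary. The proofs compare the Hodge bundle with a capacity of quasi-Fuchsian manifolds.
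\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Lyapunov exponents of the Hodge bundle}

Let $g\geq 2$, let $\mu=(m_1,\ldots,m_n)$ be a partition of $2g-2$, and let $\cH(\mu)$ be the stratum of abelian differentials $(X,\omega)$ of type $\mu$. By an {\em invariant measure} we mean an ergodic ${\rm SL}(2,\R)$-invariant probability measure on the area one locus of a stratum. The main example is the normalized Masur--Veech measure of a connected component. We write $\E$ for averages.

For $z$ in the unit disc $\D$, let $X_z$ be the marked Riemann surface on which $\omega_z=\omega+z\ol\omega$ is holomorphic. The path $t\mapsto X_{\tanh t}$ is the Teichm\"uller geodesic of $\omega$. Consider the identity of $H^1(X,\R)$, with the Hodge norm of $X$ on the source and that of $X_{\tanh t}$ on the target. Its singular values are $e^{\pm x_i(t)}$, with $x_1(t)\geq\dots\geq x_g(t)\geq 0$. The almost sure limits $\lambda_i=\lim x_i(t)/t$ are the {\em Lyapunov exponents} of the measure.

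For Masur--Veech measures, Forni~\cite{For} proved that $\lambda_g>0$, and Avila and Viana~\cite{AV} proved that the exponents are distinct. Neither proof gives estimates that are uniform in $g$.

\subsection{Volumes and Siegel--Veech constants}

The conjectures of Eskin and Zorich were proved for simple zeros in~\cite{CMZ}, for a single zero by Sauvaget~\cite{Sau} (under an assumption on a metric), and in general in~\cite{Agg1,Agg2,CMSZ}. With labelled zeros, and uniformly in $\mu$ as $g\to\infty$, we have
\begin{equation}\label{EZ}
{\rm Vol}(\mu)\sim\frac{4}{\prod (m_i+1)},\qquad c_{\rm area}(\mu)\to\frac12,\qquad
\frac{{\rm Vol}(\mu)^{\rm odd}}{{\rm Vol}(\mu)^{\rm even}}\to 1
\end{equation}
(see~\cite[Theorems 1.5 and 1.6]{CMSZ}). Hyperelliptic components have negligible volume~\cite{AEZ}. The formula of Eskin, Kontsevich and Zorich~\cite{EKZ},
\begin{equation}\label{EKZ}
\lambda_1+\dots+\lambda_g=\frac1{12}\sum_{i=1}^n\frac{m_i(m_i+2)}{m_i+1}+\frac{\pi^2}{3}c_{\rm area},
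\end{equation}
then gives the asymptotics of the sum of the exponents. It does not say how this sum is shared among them. For instance, it allows half of the exponents to tend to zero.

\subsection{Two quadratic differentials}

We give $H^{1,0}(X)$ the norm $\|u\|^2=\frac i2\int u\wedge\ol u$. Suppose that $\lambda_g>0$. For almost every $\omega$, the real classes whose Hodge norm decays exponentially along the geodesic form a Lagrangian subspace $L_\omega$, the {\em stable Oseledets space}. There is an orthonormal basis $u_1,\dots,u_g$ of $H^{1,0}(X)$ with $[\re u_i]\in L_\omega$, unique up to ${\rm O}(g)$. We set
$$
q_\omega=-6\pi\,(u_1^2+\dots+u_g^2).
$$

The second differential comes from simultaneous uniformization. Two marked surfaces $X$ and $Y$ determine a quasi-Fuchsian group $\Gamma$. Its domain of discontinuity is $\Omega\sqcup\Omega^*$, with $\Omega/\Gamma=X$ and $\Omega^*/\Gamma=\ol Y$. The Schwarzian derivative of the Riemann map $\D\to\Omega$ is a holomorphic quadratic differential $S(X,Y)$ on $X$. We set
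$$
S_\omega=\lim_{r\to1}S(X,X_r).
$$
We will see that this limit exists almost surely. It is the endpoint of the geodesic on the Bers boundary of Teichm\"uller space.

\subsection{Statement of the results}

Our first theorem is a version of Forni's theorem that is uniform in the genus.

\begin{myth}\label{th:exp}
For every $\eps>0$ there is $\delta>0$ with the following property. For every $g$ and every non-hyperelliptic component of a stratum in genus $g$, at most $\eps g$ of the exponents $\lambda_1,\dots,\lambda_g$ are smaller than $\delta$.
\end{myth}

For the minimal strata, this is matched by a known upper bound.

\begin{mycor}\label{cor:min}
Consider the odd or the even components of $\cH(2g-2)$, and let $1\leq j_g\leq g$. As $g\to\infty$, the exponent $\lambda_{g+1-j_g}$ tends to $0$ if and only if $j_g/g$ tends to $0$.
\end{mycor}

Our second theorem describes the Oseledets space.

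\begin{myth}\label{th:bers}
As $g\to\infty$, uniformly over all non-hyperelliptic components,
$$
\E\int_X|q_\omega-S_\omega|=o(g).
$$
\end{myth}

\begin{remark}
Each of the two differentials has norm of order $g$. Indeed, by Forni's variational formula, the pairing of $q_\omega$ with the Beltrami differential $\ol\omega/\omega$ has a real part of mean $-6\pi\sum\lambda_i$. Thus $\E\int|q_\omega|\geq\pi(g-1)$ by~\eqref{EKZ}. Formula~\eqref{EKZ} computes this one linear functional of $q_\omega$, while Theorem~\ref{th:bers} identifies the differential itself.
\end{remark}

\subsection{A general statement}

A {\em frame} on $X$ is a holomorphic universal covering $p:\D\to X$, or equivalently a unit tangent vector for the hyperbolic metric. We draw $(X,\omega)$ from an invariant measure, we draw a frame uniformly, and we set $\tom=\sqrt g\,p^*\omega$. This is a random holomorphic form on $\D$ with an ${\rm Aut}(\D)$-invariant law. The mean of $|\tom(0)|^2$ is bounded by a universal constant. Hence these laws are tight for the topology of locally uniform convergence.

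\begin{mydef}
A sequence of invariant measures, in genera $g=g_k$, is {\em locally planar} if the following two conditions hold.
\begin{itemize}
\item[(P1)] The hyperbolic injectivity radius at $p(0)$ tends to infinity in probability.
\item[(P2)] No limit law of $\tom$ has an atom at the zero form.
\end{itemize}
\end{mydef}

\begin{myth}\label{th:gen}
Consider a locally planar sequence, and set $G_t=\sum_{i=1}^g\cosh^{-2}x_i(t)$.
\begin{enumerate}
\item There is a universal constant $c>0$ such that
$$
\liminf_{k\to\infty}\frac{\E G_t}{g}\geq\frac{c}{1+t}\quad\text{for all $t\geq 0$},\qquad\text{and}\qquad
\lim_{t\to\infty}\limsup_{k\to\infty}\frac{\E G_t}{g}=0.
$$
\item For every $0<\eps\leq1$ we have $\liminf_{k}\lambda_{g+1-\lceil\eps g\rceil}>0$.
\item If $\lambda_g>0$ for all $k$, then $\E\int_X|q_\omega-S_\omega|=o(g)$.
\end{enumerate}
\end{myth}

\begin{mypr}\label{pr:planar}
Every sequence of non-hyperelliptic components with $g\to\infty$ is locally planar.
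\end{mypr}

Theorem~\ref{th:bers} follows from these two statements. So does Theorem~\ref{th:exp}, because Forni's theorem takes care of the finitely many components of bounded genus.

\begin{remark}
Take any invariant measure and lift it along a tower of characteristic covers whose groups have trivial intersection. The injectivity radius tends to infinity, and the law of $\tom$ changes only by a convergent scalar factor. So Theorem~\ref{th:gen} applies. In particular, the proportion of zero exponents tends to $0$ along the tower, even if the base has $\lambda_2=0$.
\end{remark}

\subsection{Some comments on Theorem~\ref{th:gen}}

It is natural to expect that $\lambda_g\to0$ along every sequence of strata with $g\to\infty$. When the largest $m_i$ tends to infinity, this follows from~\cite{YZ,EKMZ} (see Section~\ref{sec:asympt}). {\em We do not prove it when the $m_i$ are bounded.} The lower bound in Theorem~\ref{th:gen}(1) is a finite-time substitute: on average, a proportion of order at least $1/t$ of the numbers $x_i(t)/t$ are $O(\log t/t)$. Our constant $\delta$ is not effective, and hyperelliptic components are not covered.

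Several ideas come from earlier work. The Grunsky operator was interpreted as a universal period matrix in~\cite{TT}, following~\cite{NS}. Lemma~\ref{lem:berg} is a variant of Kazhdan's theorem on Bergman metrics (see~\cite{McM}). We use invariant limits of framed surfaces as in~\cite{ABB}. Proposition~\ref{pr:decay} is an averaged, genus-independent relative of the fact that limit sets of surface groups have zero area or fill the sphere~\cite{Bon}, and its recurrence step recalls Sullivan's rigidity theorem~\cite{Sul}. The proof of Proposition~\ref{pr:ohm} adapts an argument of Brock and Dunfield~\cite{BD}. The counting in Section~\ref{sec:planar} is in the spirit of~\cite{GPY}. For simple zeros, Bowen, Rafi and Vallejos~\cite{BRV} identified the local limit of the flat metric.

\subsection{Plan of the paper}

In Section~\ref{sec:qf} we compare the Hodge structures of two surfaces by means of their quasi-Fuchsian group. This reduces $G_t$ to a capacity. In Section~\ref{sec:decay}, which is the core of the paper, we show that this capacity decays uniformly in the genus. Section~\ref{sec:planar} deduces Proposition~\ref{pr:planar} from~\eqref{EZ}. Section~\ref{sec:asympt} proves Theorem~\ref{th:gen} and Corollary~\ref{cor:min}.

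The letters $c$ and $C$ denote positive constants, which are universal unless we indicate otherwise. We write $dA$ for the Euclidean area and $dA_h$ for the hyperbolic area.

\section{Hodge norms and quasi-Fuchsian groups}\label{sec:qf}

\subsection{The period operator}

Let $X$ and $Y$ be marked surfaces of genus $g$. The space $H^{1,0}(Y)$ is the graph of an operator $Z=Z(X,Y):H^{1,0}(X)\to H^{0,1}(X)$, which depends holomorphically on $Y$. By the Riemann relations, there is an orthonormal basis with
\begin{equation}\label{takagi}
Zu_i=\tanh(x_i)\,\ol{u_i},\qquad x_1\geq\dots\geq x_g\geq0 .
\end{equation}
The classes $\re u_i$ and $\im u_i$ are orthogonal for both Hodge norms. When we pass from $X$ to $Y$, their norms are multiplied by $e^{-x_i}$ and $e^{x_i}$ respectively. Using the Hilbert--Schmidt norm, we set
$$
G(X,Y)=g-\|Z\|^2=\sum_i\cosh^{-2}x_i,\qquad q(Z)=-6\pi\sum_i u_i\cdot\ol{Zu_i}.
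$$
The quadratic differential $q(Z)$ can be computed in any orthonormal basis. By the Cauchy--Schwarz inequality,
\begin{equation}\label{qlip}
\int_X|q(Z)-q(Z')|\leq6\pi\sqrt g\,\|Z-Z'\| .
\end{equation}

\subsection{The capacity}

Let $\Gamma$, $\Omega$ and $\Omega^*$ be as in the introduction. A frame lifts to a Riemann map $\Phi:\D\to\Omega$, and we put $x=\Phi(0)$. There is a unique affine coordinate on the sphere, the {\em normalized coordinate}, in which
$$
\Phi(b)=b^{-1}+\sum_{n\geq1}c_nb^n .
$$
In this coordinate the complement of $\Omega$ lies in $\{|w|\leq2\}$. By the area theorem, the area of $\Omega^*$ is $\pi\rho(x)$, where
$$
\rho(x)=1-\sum_{n\geq 1} n|c_n|^2 .
$$

In an arbitrary affine coordinate, write the hyperbolic metric of $\Omega$ as $2|dx|/r(x)$. The change to the normalized coordinate at $x$ has derivative of modulus $r(x)/|x-w|^2$. Therefore
\begin{equation}\label{rho}
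\rho(x)=\frac1\pi\int_{\Omega^*}\frac{r(x)^2}{|x-w|^4}\,dA(w)\leq 1.
\end{equation}

\begin{mydef}
The {\em capacity} of the pair $(X,Y)$ is
$$
\capa(X,Y)=\frac1{4\pi}\int_X\rho\,dA_h=\frac1{\pi^2}\int_{(\Omega\times\Omega^*)/\Gamma}\frac{dA(x)\,dA(w)}{|x-w|^4}.
$$
The second expression shows that it is symmetric in $X$ and $Y$.
\end{mydef}

The {\em Grunsky kernel} $B=B(X,Y)$ is the bidifferential
$$
B=\left(\frac{\Phi'(a)\Phi'(b)}{(\Phi(a)-\Phi(b))^2}-\frac1{(a-b)^2}\right)da\,db
$$
on $\D\times\D$. It is invariant under the diagonal action of $\pi_1(X)$. We let $\|B\|^2$ be $\pi^{-2}$ times the integral of $|B|^2$ over the quotient. In any frame we have $B(0,b)=-\sum nc_nb^{n-1}$, and the value of $S(X,Y)$ at $0$ is $-6c_1\,db^2$. It follows that
\begin{equation}\label{Bnorm}
\|B\|^2=g-1-\capa(X,Y),\qquad\int_X|S-S'|\leq6\pi\sqrt g\,\|B-B'\|,
\end{equation}
where the primes refer to a second pair $(X,Y')$.

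\subsection{Comparison for large injectivity radius}

\begin{mypr}\label{pr:comp}
Let $X_k$ be surfaces of genus $g=g_k$ such that, for every $R$, the set $\{\inj<R\}$ has hyperbolic area $o(g)$. Let $Y_k$ be at bounded Teichm\"uller distance from $X_k$. Then
$$
G(X_k,Y_k)-\capa(X_k,Y_k)=o(g),\qquad\int_{X_k}\big|q(Z(X_k,Y_k))-S(X_k,Y_k)\big|=o(g).
$$
\end{mypr}

Note that the hypothesis forces $g\to\infty$. We mostly drop the index $k$. Given a frame, we write $u(a)$ for the coefficient of $db$ in $p^*u$ at $a\in\D$. The quantity $\kappa=\pi\sum|u_i(0)|^2$ is a function on $X$, of mean $g/(g-1)$.

\begin{mylem}\label{lem:berg}
We have $\int_X|\kappa-1|\,dA_h=o(g)$.
\end{mylem}

\begin{proof}
The Bergman density increases under restriction to a subdomain. Hence $\kappa\leq\coth^2(R/2)$ where $\inj\geq R$. Since the mean of $\kappa$ tends to $1$, it suffices to show that the integral of $\kappa$ over $\{\inj<\eps_0\}$ is $o(g)$ for some universal $\eps_0$.

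For small $\eps_0$, each component $T$ of this set lies in a standard collar $T'$, and both components of $T'\smallsetminus T$ have modulus at least $1$. Using the Laurent basis of $T'$, the Bergman mass of $T$ is at most $\sum_{n\in\Z}e^{-4\pi|n|}\leq2$. The collars are disjoint, have area at least $1$, and lie in $\{\inj<2\}$. So there are $o(g)$ of them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:comp}]
Given a frame and a point $a\in\D$, let $\varphi_a\in H^{1,0}(X)$ be the form of norm one that maximizes $\re\varphi_a(a)$. Thus $\varphi_0=\sqrt{\pi/\kappa}\,\sum\ol{u_i(0)}\,u_i$, and
$$
\|Z\|^2=\frac1{4\pi}\int_X\kappa\,\|Z\varphi_0\|^2\,dA_h,\qquad q(Z)(0)=-6\sqrt{\pi\kappa}\;\ol{Z\varphi_0}(0).
$$
We also have $|q(Z)(0)|\leq6\kappa$. By Lemma~\ref{lem:berg}, it suffices to show that, in probability over the frame,
\begin{equation}\label{local}
\|Z\varphi_0\|^2-(1-\rho)\to0,\qquad\sqrt\pi\;\ol{Z\varphi_0}(0)-c_1\to0 .
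\end{equation}
By the same lemma and extraction, we may consider a deterministic sequence of frames such that $\inj(p(0))\to\infty$, and $\kappa(p(a))\to1$ for $a=0$ and for almost every $a$. On each compact subset of $\D$, the map $p$ is eventually injective. So the lifts of forms of bounded $L^2$ norm have weak local limits in $L^2(\D)$.

If $\kappa(p(a))\to1$, then a limit of $p^*\varphi_a$ has norm at most $1$ and takes at $a$ the largest value allowed by this bound. Hence it is the normalized reproducing form of $\D$ at $a$. This form has norm one, so no mass of $\varphi_a$ is lost in the limit. In particular $p^*\varphi_0\to db/\sqrt\pi$.

We realize $Y$ by a Beltrami coefficient on $X$ whose norm stays away from $1$. Then $\Phi_k$ extends to a uniformly quasiconformal map of the sphere, such that $F_k(b)=\ol{\Phi_k(1/\ol b)}$ is holomorphic on $\D$ for the structure $Y$. After extraction, $\Phi_k\to\Phi$ and $F_k\to F$ uniformly. Quasicircles have zero area, so $\rho$ and the $c_n$ converge. We use the same letters for their limits.

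Let $\beta_k=\varphi_0+Z\varphi_0+df_k$ be the $Y$-holomorphic form in the class of $\varphi_0+Z\varphi_0$. Its norm on $Y$ satisfies
\begin{equation}\label{sumone}
\|\beta_k\|^2_Y+\|Z\varphi_0\|^2=1 .
\end{equation}
After extraction, the lifts of $\beta_k$ tend to a form $\beta$ that is holomorphic in the coordinate $F$, and the lifts of $Z\varphi_0$ tend to an antiholomorphic form $\alpha$. The form $df_k$ is orthogonal to all $\varphi_a$ and $\ol{\varphi_a}$. Hence its limit is orthogonal to all $L^2$ harmonic forms on $\D$. So the harmonic part of $\beta$ is $db/\sqrt\pi+\alpha$.

On the unit circle we have $F(b)=b+\sum\ol{c_n}\,\ol b^n$. So the harmonic part of $dF$ is $db+\sum n\,\ol{c_n}\,\ol b^{n-1}d\ol b$. The form $\gamma=\sqrt\pi\,\beta-dF$ is holomorphic in the coordinate $F$, and its harmonic part $\alpha'$ is antiholomorphic. A closed $L^2$ form on $\D$ differs from its harmonic part by a limit of differentials of compactly supported functions. Therefore
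$$
0\leq\frac i2\int_\D\gamma\wedge\ol\gamma=-\|\alpha'\|^2 .
$$
We get $\gamma=0$ and $\sqrt\pi\,\ol\alpha=\sum nc_nb^{n-1}db$. This is the second part of~\eqref{local}.

By lower semicontinuity, $\liminf\|Z\varphi_0\|^2\geq\|\alpha\|^2=1-\rho$, and $\liminf\|\beta_k\|_Y^2\geq\Area(F(\D))/\pi=\rho$. In view of~\eqref{sumone}, the first part of~\eqref{local} follows.
\end{proof}

\subsection{A lower bound for the capacity}

\begin{mypr}\label{pr:ohm}
If $X$ and $Y$ are at Teichm\"uller distance $t$, then $\capa(X,Y)\geq cg/(1+t)$.
\end{mypr}

\begin{proof}
Let $h$ be the harmonic function on $\mathbb H^3/\Gamma$ given by the visual measure of $\Omega^*$. At a small height $y$ above $x\in\Omega$, we have $h\sim\frac{y^2}{\pi}\int_{\Omega^*}|x-w|^{-4}dA(w)$. So the flux of $\nabla h$ through each level set is $2\pi\capa(X,Y)$. The integral of $|\nabla h|^2$ over $U=\{\frac14<h<\frac34\}$ is thus $\pi\capa(X,Y)$.

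A regular level set is a closed surface homologous to $X$. A least area cycle in this class exists in the convex core. Its components are stable minimal surfaces, so each has area at least $\pi|\chi|$ (this is due to Uhlenbeck, see~\cite{BD}). Their total $|\chi|$ is at least $2g-2$, because they map to $X$ with total degree one. By the coarea formula,
$$
\pi(g-1)\leq\int_U|\nabla h|\leq\big(\pi\capa(X,Y)\,{\rm Vol}(U)\big)^{1/2}.
$$

A point at distance $s$ from the convex core sees a round disc contained in $\Omega$ or in $\Omega^*$ with visual measure $(1+\tanh s)/2$. Hence $U$ lies in the $1$-neighborhood of the core. The bending lamination has length at most $Cg$ by~\cite{Bri}. Together with~\cite{Sch}, this shows that the volume of this neighborhood exceeds the renormalized volume by at most $Cg$. The renormalized volume is at most $3\pi(2g-2)t+Cg$ by~\cite{KM}. Thus ${\rm Vol}(U)\leq Cg(1+t)$.
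\end{proof}

\section{Decay of the capacity}\label{sec:decay}

We write $\capa_t=\capa(X,X_{\tanh t})$. In this section we prove the following statement.

\begin{mypr}\label{pr:decay}
If a sequence of invariant measures satisfies {\rm(P2)}, then
$$
\lim_{t\to\infty}\limsup_{k\to\infty}\;\E\capa_t/g=0 .
$$
\end{mypr}

\subsection{The energy of a deformation}

Consider a triple $(X,\omega,Y)$ and the quasi-Fuchsian group of $(X,Y)$. Let $v$ be a continuous vector field on the sphere such that $\ol\partial v=\ol\omega/\omega$ on $\Omega$ and $\ol\partial v=0$ elsewhere. It is unique up to a M\"obius field, that is, up to a polynomial of degree at most $2$. For $w,w'\in\Omega^*$ we set
$$
\ell(w,w')=v'(w)+v'(w')-2\,\frac{v(w)-v(w')}{w-w'} .
$$
This is the logarithmic variation of $dw\,dw'/(w-w')^2$ along $v$. So $\ell$ depends neither on the affine coordinate nor on the choice of $v$, and it is $\Gamma$-invariant. We define
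$$
\cE(X,\omega,Y)=\int_{(\Omega^*\times\Omega^*)/\Gamma}|\ell(w,w')|^2\,\frac{dA(w)\,dA(w')}{|w-w'|^4}.
$$

\begin{mylem}\label{lem:rigid}
Let $(X_k,\omega_k,Y_k)$ be random triples such that the laws of $(X_k,\omega_k)$ satisfy {\rm(P2)}. If $\E\,\cE=o(g)$, then $\E\capa(X_k,Y_k)=o(g)$.
\end{mylem}

No bound on the distance from $X_k$ to $Y_k$ is assumed here.

\begin{proof}[Proof of Proposition~\ref{pr:decay} assuming Lemma~\ref{lem:rigid}]
Let $\Psi_z$ be the normalized quasiconformal map with Beltrami coefficient $z\,\ol\omega/\omega$ on $\D$ and $0$ outside. It depends holomorphically on $z$, and it uniformizes the pair $(X_z,X)$. The Grunsky kernel of $\Psi_z$ on the exterior of $\D$ is the mirror image of $B_z=B(X,X_z)$. By~\eqref{Bnorm}, $B_z$ is therefore a bounded antiholomorphic function with values in a Hilbert space:
\begin{equation}\label{series}
B_z=\sum_{n\geq1}B^{(n)}\,\ol z^n,\qquad\sum_{n\geq 1}\|B^{(n)}\|^2\leq g-1 .
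\end{equation}
Rotating $z$ amounts to rotating $\omega$. So $\E\capa_t$ is non-increasing in $t$.

We have $(1-|z|^2)\,\ol\omega=\ol{\omega_z}-\ol z\,\omega_z$. Hence $(1-|z|^2)\,\partial_z\Psi_z=v\circ\Psi_z$, where $v$ is a field attached to the triple $(X_z,\omega_z,X)$. It follows that
$$
\cE(X_z,\omega_z,X)=\pi^2(1-|z|^2)^2\,\|\partial_{\ol z}B_z\|^2 .
$$
Now~\eqref{series} gives
$$
\int_\D\cE(X_z,\omega_z,X)\,\frac{dA(z)}{1-|z|^2}=\pi^3\sum_{n\geq 1}\frac n{n+1}\|B^{(n)}\|^2\leq\pi^3g .
$$
Let $\cE_t$ be the energy at $z=\tanh t$. After averaging, we get $\int_0^\infty\E\,\cE_t\,\tanh t\,dt\leq Cg$.

Suppose that the proposition fails. Then there are $\eps>0$, a subsequence, and times $T_k\to\infty$ such that $\E\capa_{2T_k}\geq\eps g$. We can choose $t_k\in[T_k,2T_k]$ with $\E\,\cE_{t_k}\leq Cg/T_k$, and we still have $\E\capa_{t_k}\geq\eps g$. Put $z=\tanh t_k$. After rescaling to area one, $(X_z,\omega_z)$ has the same law as $(X,\omega)$. Since the capacity is symmetric, the triples $(X_z,\omega_z,X)$ contradict Lemma~\ref{lem:rigid}.
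\end{proof}

\subsection{Localization of the energy}

Given a frame, let $I=\iint_{\Omega^*\times\Omega^*}|\ell|\,dA\,dA$, computed in the normalized coordinate. This is a function on $X$.

\begin{mylem}\label{lem:loc}
We have $\int_XI^2\,dA_h\leq C\,\cE$.
\end{mylem}

\begin{proof}
For $x\in\Omega$ and $w,w'\in\Omega^*$, the distance from $w$ to $w'$ in the normalized coordinate at $x$ is
$$
d_x(w,w')=\frac{r(x)\,|w-w'|}{|x-w|\,|x-w'|}\leq4 .
$$
Set $N(w,w')=\int_\Omega d_x(w,w')^4\,dA_h(x)$. Let $e(x)$ be the integral of $|\ell|^2/N$ over $\Omega^*\times\Omega^*$, for the Lebesgue measure of the normalized coordinate at $x$. This measure is $d_x^4$ times the M\"obius-invariant measure $dA\,dA/|w-w'|^4$. By unfolding, $\int_Xe\,dA_h=\cE$.

By the Cauchy--Schwarz inequality, it remains to show that $\iint N\,dA\,dA\leq C$ in any normalized coordinate. In such a coordinate $\Omega^*$ has area at most $\pi$, and $\Omega$ contains $\{|x|>2\}$. The region $\{|x|>4\}$ thus has bounded hyperbolic area, and its contribution is bounded. For $|x|\leq4$ we use
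$$
d_x^4\leq8\,r(x)^4\big(|x-w|^{-4}+|x-w'|^{-4}\big).
$$
By~\eqref{rho}, this gives $\iint d_x^4\,dA\,dA\leq16\pi^2r(x)^2$. As $dA_h=4\,dA/r^2$, this contribution is bounded as well.
\end{proof}

\subsection{Passing to an invariant limit}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
To a framed triple we attach the data $(\Phi,\sigma,v,\tom)$, written in the normalized coordinate. Here $\sigma$ is the Lebesgue measure on $\Omega^*$, and $v$ is chosen to vanish at $0,1,\infty$.

The first three entries lie in a compact metrizable space, namely the space of all triples such that:
\begin{itemize}
\item $\Phi$ is a normalized univalent map (with locally uniform convergence);
\item $\sigma$ is a measure dominated by Lebesgue measure and supported outside $\Phi(\D)$ (with weak convergence);
\item $v$ vanishes at $0,1,\infty$ and $|\ol\partial v|\leq1$ (with uniform convergence).
\end{itemize}
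The group ${\rm Aut}(\D)$ acts continuously by change of frame. An element $\gamma$ replaces $\Phi$ by $M\circ\Phi\circ\gamma$, where the M\"obius map $M$ restores the normalization. It replaces $\sigma$ by $M_*(|M'|^2\sigma)$, $v$ by $M_*v$ minus a M\"obius field, and $\tom$ by $\gamma^*\tom$.

The laws of our data are invariant and tight. Let $(\Phi,\sigma,v,\tom)$ now be distributed according to a limit law, and let $\Omega=\Phi(\D)$. By (P2) we have $\tom\neq0$ almost surely. Hence $\ol\partial(\Phi^*v)=\ol\tom/\tom$ on $\D$, by dominated convergence. Also $\E|\tom(0)|^2<\infty$, by Fatou's lemma. Before the limit, the mean mass of $\sigma$ is $\pi\,\E\capa/(g-1)$. So we must show that the invariant event $A=\{\sigma\neq0\}$ has probability zero.

\smallskip
{\em Step 1: $v$ agrees with a M\"obius field on $\supp\sigma$.} Let $v[w_1,\dots,w_4]$ be the third divided difference of $v$. Before the limit, we have on $(\Omega^*)^4$
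\begin{multline*}
\ell(w_1,w_2)-\ell(w_2,w_3)+\ell(w_3,w_4)-\ell(w_4,w_1)\\
=-2(w_1-w_3)(w_2-w_4)\,v[w_1,\dots,w_4].
\end{multline*}
Therefore
$$
\int\big|v[w_1,\dots,w_4]\big|\prod_{i<j}|w_i-w_j|\;d\sigma^{\otimes4}\leq C\,I .
$$
The product cancels all denominators, so the left-hand side is a continuous function of $(\sigma,v)$. By Lemma~\ref{lem:loc} its mean tends to $0$, so it vanishes almost surely in the limit. Thus all third divided differences of $v$ vanish on $\supp\sigma$, which proves the claim.

\smallskip
{\em Step 2: almost surely on $A$, we have $\partial\Omega\subset\supp\sigma$.} If we move the frame to $b\in\D\smallsetminus\{0\}$, the mass of $\sigma$ becomes
$$
f(b)=\int\frac{(1-|b|^2)^2\,|\Phi'(b)|^2}{|\Phi(b)-w|^4}\,d\sigma(w).
$$
We apply the Poincar\'e recurrence theorem to the translations along the real diameter. Almost surely on $A$, the function $f(s)$ does not tend to $0$ as $s\to1$. By rotation invariance and Fubini's theorem, the same holds for $f(se^{i\theta})$, for almost every $\theta$.

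By the area theorem, $(1-|b|^2)\,\Phi'(b)\to0$ as $|b|\to1$. So, for almost every $\theta$, the radial limit of $\Phi$ at $e^{i\theta}$ lies in $\supp\sigma$. These limits are dense in $\partial\Omega$, because the harmonic measure of a simply connected domain has full support.

\smallskip
{\em Step 3: a bounded primitive.} By the first two steps, on $A$ there is a unique field $v_0$ that differs from $v$ by a M\"obius field and vanishes on $\partial\Omega$. By uniqueness, $W=\Phi^*v_0$ is a measurable and equivariant function of the data.

In a normalized coordinate, $\partial\Omega$ is a connected subset of $\{|w|\leq2\}$ of logarithmic capacity $1$. It has diameter at least $1$, so it contains three points at mutual distances at least $1/2$. Since $v_0$ vanishes at these points and $|\ol\partial v_0|\leq1$, the spherical norm of $v_0$ is at most $C$. Thus $|W(0)|\leq C$. This holds in every frame, so the hyperbolic norm of $W$ is at most $C$ everywhere.

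\smallskip
{\em Step 4: conclusion.} Contracting $W$ with $\tom^2$ gives a $(1,0)$-form $\zeta$ on $\D$, and $d\zeta=\ol\tom\wedge\tom$ in the sense of distributions. By Step 3, the form $\E(\mathbf 1_A\zeta)$ is well defined and locally bounded. It is invariant under ${\rm Aut}(\D)$, hence zero. Therefore $\E(\mathbf 1_A\,\ol\tom\wedge\tom)=0$. Since $\tom\neq0$ almost surely, the event $A$ has probability zero.
\end{proof}

\section{Local geometry of strata}\label{sec:planar}

In this section we prove Proposition~\ref{pr:planar}. We fix a non-hyperelliptic component and label the zeros. We denote the set of zeros by $\Sigma$, and we put $d=2g+n-1$.

Let $\Pr$ be the normalized Lebesgue measure on the locus of flat area at most $g$. By~\eqref{EZ}, this locus has volume at least $c^gg^d$, and the constant $c_{\rm area}$ of the component is at most $C$. Rescaling to area one maps $\Pr$ to the Masur--Veech measure. Moreover the area lies in $[g/2,g]$ with probability $1-2^{-d}$. So we may work with $\Pr$, and with $p^*\omega$ in place of $\tom$.

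\subsection{Triangulations with short edges}

We add to $\Sigma$ a maximal set of points at flat distance at least $1$ from $\Sigma$ and from each other. Let $P$ be the resulting set. The balls of radius $1/2$ around the added points are disjoint, so at most $4g/\pi$ of them are embedded discs. Any other added point lies in a cylinder of circumference less than $1$ and of height at least $\sqrt3$. Such a cylinder, of height $h$ and modulus $M$, contains at most $2h\leq2\sqrt{gM}$ added points.

We apply the Siegel--Veech formula~\cite{Vee} to the holonomy vectors of the cylinders, each divided by the square root of its area. It shows that the mean number of cylinders of modulus at least $M$ is at most $Cc_{\rm area}/M$. Hence the sum of $\sqrt M$ over the cylinders with $M\geq1$ has bounded mean. So $|P|\leq5g$ with probability $1-O(g^{-1/2})$. We assume this from now on.

Take a Delaunay triangulation with vertex set $P$ (see~\cite{MS}). It has at most $21g$ edges. Its edges, and those of the dual Voronoi graph, have length at most $2$. By a {\em type} we mean an isomorphism class of triangulations of genus $g$ with at most $5g$ vertices.

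\begin{mylem}\label{lem:vol}
Fix a type, an integer $e\geq0$, and $0<\eta\leq1$. Consider the surfaces that have a geodesic triangulation of this type such that:
\begin{itemize}
\item the zeros are vertices, and all edges have length at most $2$;
\item some $e$ edges join zeros, have length at most $2\eta$, and are independent in $H_1(X,\Sigma)$.
\end{itemize}
This set has probability at most $C^gg^{-2g}\eta^{2e}$.
\end{mylem}

\begin{proof}
We choose the positions of the zeros and the $e$ edges, in at most $C^gg^n$ ways. It suffices to show that each choice contributes a volume at most $C^g\eta^{2e}$. Let $P$ be the vertex set and let $n'=|P|-n$. The edge vectors define an element of the middle term of the sequence
$$
0\to\C^{n'}\to H^1(X,P;\C)\to H^1(X,\Sigma;\C)\to0,
$$
which is exact over $\Z$.

Let $Q$ be the set of cocycles that satisfy the length bounds. If we add to $Q$ the unit polydisc of $\C^{n'}$, then all edges have length at most $4$ and the $e$ chosen edges are unchanged. We complete these $e$ edges to a basis of $H_1(X,P;\Q)$ made of edges. This shows that the enlarged set has volume at most $(16\pi)^{d+n'}\eta^{2e}$. By Fubini's theorem, the image of $Q$ in $H^1(X,\Sigma;\C)$ has volume at most $C^g\eta^{2e}$.

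It remains to bound the number of surfaces above a point of this image. In the fiber $\R^{2n'}$, each of the $F\leq14g$ triangles must be positively oriented, which is a strict quadratic inequality. By Warren's theorem~\cite{War}, these inequalities define a set with at most $\exp(8F)$ components. Along a component, the cone angles and the periods relative to $\Sigma$ are constant. So each component gives at most one point of the stratum.
\end{proof}

\begin{mylem}\label{lem:count}
There are at most $C^gg^{2g}$ types. For fixed $L$, at most $C(L)^gg^{2g-s/3}$ of them admit $s$ disjoint, essential, pairwise non-homotopic simple closed curves that cross the dual graph at most $Lg$ times in total.
\end{mylem}

\begin{proof}
We first show that there are at most $C^Eh^{2h}$ rooted maps of genus $h$ with $E$ edges. The edges split into a spanning tree, a dual spanning tree, and $2h$ other edges. The spanning tree with all remaining half-edges is a plane tree. The $2h$ edges are obtained by choosing $4h$ half-edges and pairing them, and there are at most $(4h)^{2h}$ pairings. The result has one face, in which the last edges are non-crossing chords. This proves the bound, and the first assertion follows.

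Now superimpose the curves on the dual graph, cut along them, and cap the boundaries with discs. We get $\nu$ maps with at most $C(L)g$ edges in total. Their genera satisfy $\sum h_i=g-s+\nu-1$. Let $\nu_0$ be the number of maps of genus $0$, and let $\nu_1=\nu-\nu_0$. Each map of genus $0$ has at least three caps, so $\nu_0\leq2s/3$.

Choose a spanning tree in the incidence graph of the pieces. List the pieces in depth-first order, and root each of them on the cap that is glued to its parent. The following data cost a factor $C(L)^g$: the tree, the genera and sizes of the pieces, the positions of the caps, one marked edge on each cap, and the choice of the caps glued along the tree. The other $s-\nu+1$ gluings cost a factor at most $(2s)^{s-\nu+1}$, and $s\leq3g$. Finally,
$$
\prod_i h_i^{2h_i}\leq\prod_{h_i>0}h_i^2\,g^{2h_i-2}\leq4^g\,g^{2\sum h_i-2\nu_1}.
$$
The total exponent of $g$ is thus $2g-s+\nu_0-\nu_1-1\leq2g-s/3$.
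\end{proof}

We combine the two lemmas. For every $\eps>0$ there is $\eta=\eta(\eps)<1/2$ such that, for every fixed $L$, the following hold with probability tending to $1$:
\begin{itemize}
\item[(a)] a family of curves as in Lemma~\ref{lem:count}, crossing the Voronoi graph at most $Lg$ times, has fewer than $\eps g$ members;
\item[(b)] the Delaunay edges of length at most $2\eta$ span a subspace of $H_1(X,\Sigma)$ of dimension less than $\eps g$.
\end{itemize}
In (b) we used that an edge of length less than $1$ joins zeros.

\subsection{Proof of (P2)}

Assume (a), with $L=42$, and (b). Let $V$ be the flat $\eta'$-neighborhood of $\Sigma$, for a generic $\eta'\in[\eta/2,\eta]$. A loop in $V$ crosses only Voronoi edges that are dual to edges of length at most $2\eta$. So it is homotopic to a loop made of such edges. By (b), the total genus of $V$ is at most $\eps g/2$.

The distance to $P$ is strictly convex along a Voronoi edge, so $\partial V$ crosses each such edge at most twice. By (a), the essential components of $\partial V$ lie in fewer than $\eps g$ homotopy classes.

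For a subsurface $U$, fill in the boundary curves that bound discs in $X$, and let $\chi_-(U)$ be the sum of $\max(0,-\chi)$ over the resulting components. This quantity is monotone under inclusion. A homotopy class occurs at most twice in the boundaries of the components with $\chi<0$. Hence $\chi_-(V)\leq3\eps g$.

Let $V_s$ be the set of points at hyperbolic distance more than $s$ from $X\smallsetminus V$, and let $a(s)$ be its hyperbolic area. For almost every $s$, the length of $\partial V_s$ is $-a'(s)$. The isoperimetric inequality in curvature $-1$ (see~\cite[\S2.2]{BZ}) gives
$$
a(s)\leq-a'(s)+4\pi\chi_-(V_s)\leq-a'(s)+12\pi\eps g .
$$
Therefore $a(s)\leq12\pi\eps g+4\pi g\,e^{-s}$.

A point outside $V$ is the center of an immersed flat disc of radius $\eta'$. By the Schwarz lemma, the hyperbolic norm of $\omega$ at this point is at least $\eta/4$. So the probability that $p^*\omega$ has norm less than $\eta/4$ on the whole closed ball of radius $s$ is at most $C(\eps+e^{-s})+o(1)$. This condition defines an open neighborhood of the zero form. Since $\eps$ and $s$ are arbitrary, (P2) follows. \qed

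\subsection{Proof of (P1)}

Fix $R$ and $\eps$, and suppose that $\{\inj<R\}$ has area at least $\eps g$. The shortest loop at a point of this set is homotopic to a simple closed geodesic of length at most $2R$. The points attached to a given geodesic have area at most $4\sinh R$. By the collar lemma, each such geodesic crosses at most $C(R)$ others. So there are $c_1g$ disjoint ones, with $c_1=c_1(R,\eps)>0$.

In the standard collar of each of them, next to one boundary component, we choose an annulus of constant width. We can arrange that its width and its area are at least $c_2(R)$, and that its diameter is at most $C(R)$. These annuli are disjoint.

By tightness, (P2), and Markov's inequality, there is a compact set $\mathcal F$ of non-zero holomorphic forms on $\D$ with the following property. For large $g$, with probability at least $1-\eps$, the points that carry no frame with $p^*\omega\in\mathcal F$ have area at most $c_1c_2g/2$. In this case, half of the annuli contain a point that carries such a frame. By compactness of $\mathcal F$, every path crossing one of these annuli has flat length at least $c_3=c_3(\mathcal F,R)>0$.

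On each of these annuli we choose a smooth function of flat gradient at most $2/c_3$, which is at most $0$ on one boundary component and at least $1$ on the other. Almost every level between $0$ and $1$ contains a simple closed curve homotopic to the core. The Voronoi graph has total length at most $42g$. By averaging over the level, we obtain $c_1g/2$ such curves that cross it at most $84g/c_3$ times in total.

By (a), the probability of this last event tends to $0$. So $\{\inj<R\}$ has area at least $\eps g$ with probability at most $\eps+o(1)$. This proves (P1), and completes the proof of Proposition~\ref{pr:planar}. \qed

\section{Large genus asymptotics}\label{sec:asympt}

\begin{proof}[Proof of Theorem~\ref{th:gen}]
Fix $t$ and let $r=\tanh t$. The two differences in Proposition~\ref{pr:comp} are always at most $Cg$ in absolute value. By (P1), that proposition gives
\begin{equation}\label{mean}
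\E\,|G_t-\capa_t|=o(g),\qquad\E\int_X\big|q(Z(X,X_r))-S(X,X_r)\big|=o(g).
\end{equation}
Statement (1) now follows from Propositions~\ref{pr:ohm} and~\ref{pr:decay}.

\smallskip
We turn to (2). Let $\Lambda=\lambda_1+\dots+\lambda_g$. We first recall the identity of Kontsevich and Forni~\cite{KZ,For},
\begin{equation}\label{KF}
\E\sum_{i=1}^g\log\cosh x_i(t)=\Lambda\,\log\cosh t .
\end{equation}
Indeed, the sum equals $-\frac12\log\det(1-Z^*Z)$, which is a potential for the curvature of the determinant of the Hodge bundle. Its hyperbolic Laplacian at $z$ is a bounded function of $(X_z,\omega_z)$, so it has constant mean. The left-hand side of~\eqref{KF} is thus a multiple of $\log\cosh t$, and letting $t\to\infty$ identifies the factor.

Let $j=\lceil\eps g\rceil$. By subadditivity of the logarithm of the norms of exterior powers, we have $t(\lambda_1+\dots+\lambda_{g-j})\leq\E\big(x_1(t)+\dots+x_{g-j}(t)\big)$. By~\eqref{KF}, we have $\E\sum_ix_i(t)\leq\Lambda t+g\log2$. Hence, for all $t$,
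\begin{equation}\label{bottom}
t\sum_{i>g-j}\lambda_i\;\geq\;\E\sum_{i>g-j}x_i(t)-g\log2 .
\end{equation}
Set $K=4/\eps$. The number of indices with $x_i(t)\leq K$ is at most $G_t\cosh^2K$. By (1), we can fix $t$ so that the mean of this number is at most $\eps g/2$ for all large $k$. The right-hand side of~\eqref{bottom} is then at least $K\eps g/2-g\log2\geq g$. Therefore $\lambda_{g+1-j}\geq1/t$ for all large $k$.

\smallskip
We finally prove (3). Write $Z(X,X_z)=\sum_{n\geq 1} Z^{(n)}z^n$, so that $\sum\|Z^{(n)}\|^2\leq g$. By Fatou's theorem and rotation invariance, the limit $Z_\omega=\lim_{r\to1}Z(X,X_r)$ exists almost surely, and
$$
\E\|Z_\omega-Z(X,X_r)\|^2=\E\sum_n(1-r^n)^2\|Z^{(n)}\|^2\leq\E\sum_n(1-r^{2n})\|Z^{(n)}\|^2\leq\E G_t .
$$
The same argument applies to~\eqref{series}. It gives a limit $B_\omega$ with $\E\|B_\omega-B_r\|^2\leq\E\capa_t$. By~\eqref{Bnorm}, the limit $S_\omega$ exists as well.

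Since $\lambda_g>0$, all the $x_i(t)$ tend to infinity. By Oseledets' theorem, the span of the classes $\re u_i$ in~\eqref{takagi} tends to $L_\omega$. Hence $q(Z_\omega)=q_\omega$. Now~\eqref{qlip}, \eqref{Bnorm} and~\eqref{mean} give
$$
\E\int_X|q_\omega-S_\omega|\leq6\pi\sqrt g\left(\sqrt{\E G_t}+\sqrt{\E\capa_t}\right)+o(g).
$$
We divide by $g$, let $k\to\infty$, and then let $t\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:min}]
One implication follows from Theorem~\ref{th:exp}. The other one follows from known results, as we now recall.

Over a Teichm\"uller curve, filter the Hodge bundle by the order of vanishing at a zero of order $m$. The $i$-th graded piece embeds in the $a_i$-th power of the cotangent line at this zero, where $a_i\leq2i-1$ is the $i$-th Weierstrass gap of the generic fiber. Its normalized degree is thus at most $a_i/(m+1)$ (see~\cite{YZ}). By~\cite{EKMZ}, the sum of the first $g-j$ exponents is at least the normalized degree of any holomorphic subbundle of rank $g-j$. The sum of all $g$ exponents equals the normalized degree of the Hodge bundle. Therefore the last $j$ exponents have sum at most $j^2/(m+1)$.

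This bound passes to Masur--Veech measures, because they are limits of Teichm\"uller curves~\cite{EMM} and the exponents are continuous along such limits~\cite{BEW}. We apply it to the last $2j$ exponents, with $m=2g-2$. We get $\lambda_{g+1-j}\leq4j/(2g-1)$ for $2j\leq g$, which tends to $0$ if $j=o(g)$.
\end{proof}

\end{document}
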